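\documentclass{article}

\usepackage{amsfonts, amsmath, amssymb}

\begin{document}

\title{Hilbert space embeddings of orderable groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated left orderable group which embeds
quasi-isometrically into a Hilbert space is virtually abelian. This
settles the conjecture of Cornulier, Tessera, and Valette for such
groups. The main step holds without orderability: every finitely
generated group admitting such an embedding has finite virtual first
Betti number.
\end{abstract}


\section{Introduction.}

Let $G$ be a group with a finite symmetric generating set $S$. We
write $|g|$ for the word length of $g\in G$ and set
$d(g,h)=|g^{-1}h|$. A map $f$ from $G$ to a Hilbert space is an {\it
embedding of distortion $D$} if
\begin{equation}
D^{-1}d(g,h)\le \|f(g)-f(h)\|\le d(g,h) \label{emb}
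\end{equation}
for all $g,h\in G$. We call $G$ {\it embeddable} if such a map exists
for some $D$. This property does not depend on $S$ and passes to
subgroups of finite index. It is equivalent to the existence of a
quasi-isometric embedding into a Hilbert space, since one can add to
the latter the coordinate $g\mapsto \delta_g\in \ell^2(G)$.

Every finitely generated virtually abelian group is embeddable.
Cornulier, Tessera, and Valette \cite{CTV} conjectured that there are
no other examples.

\medskip
{\bf Conjecture 1.1.} {\it Every finitely generated embeddable group
is virtually abelian.}
\medskip

The conjecture has been verified for the following classes, among
others.

$\bullet$ Non--amenable groups, by the results of Bourgain \cite{Bou}
and Benjamini--Schramm \cite{BS}.

$\bullet$ Virtually nilpotent groups \cite{Pau}.

$\bullet$ Polycyclic groups \cite{CTV}.

$\bullet$ Solvable groups \cite{CT}.

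None of these classes contains a group of intermediate growth. The
purpose of this paper is to treat left orderable groups, which may
have intermediate growth \cite{GM}. Their virtually abelian quotients
present the main difficulty. Each such quotient is embeddable, so an
obstruction has to come from an estimate that is uniform over all of
them.


\section{Main results}

Recall that a group is {\it left orderable} if it carries a total
order invariant under left multiplication. A countable group is left
orderable if and only if it acts faithfully on the line by
orientation preserving homeomorphisms.

\medskip
{\bf Theorem 2.1.} {\it Every finitely generated left orderable
embeddable group is virtually abelian.}
\medskip

We deduce this from two results about arbitrary embeddable groups.
Denote by $b_1(K)$ the torsion--free rank of the abelianization of a
group $K$.

\medskip
{\bf Theorem 2.2.} {\it There is an absolute constant $C$ with the
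following property. If $G=\langle S\rangle$ has an embedding of
distortion $D$, then
$$ b_1(K)\le \exp \big( C D^6|S|\big) $$
for every subgroup $K$ of finite index in $G$.}
\medskip

The dependence on $|S|$ cannot be removed. Indeed, if $S$ is a
sufficiently large Euclidean ball in $\mathbb Z^r$, then $\mathbb Z^r$
has an embedding whose distortion is bounded independently of $r$.

A group is {\it virtually indicable} if one of its subgroups of finite
index maps onto $\mathbb Z$. It is {\it locally indicable} if each of
its non--trivial finitely generated subgroups maps onto $\mathbb Z$.

\medskip
{\bf Theorem 2.3.} {\it Every finitely generated embeddable group $G$
has a finitely generated normal subgroup $N$ such that $G/N$ is
virtually abelian and $N$ is not virtually indicable.}
\medskip

{\bf Corollary 2.1.} {\it Conjecture 1.1 holds for

1) locally indicable groups;

2) groups of homeomorphisms of the line or of the circle;

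3) residually (torsion--free elementary amenable) groups.}
\medskip

We do not prove Conjecture 1.1 in full. By Theorem 2.3, it is
equivalent to a positive answer to the following question.

\medskip
{\bf Question 2.1.} {\it Is every infinite finitely generated normal
subgroup of an embeddable group virtually indicable?}


\section{Outline of the proofs.}

The first two steps restrict the growth and the quotients of an
embeddable group.

\medskip
{\bf Proposition 3.1.} {\it A finitely generated embeddable group has
subexponential growth. In particular, it is amenable.}
\medskip

{\bf Proposition 3.2.} {\it Every elementary amenable quotient of a
finitely generated embeddable group is virtually abelian.}
\medskip

Subexponential growth allows us to use three known theorems.

\medskip
{\bf Theorem 3.1.} {\it Let $G$ be a finitely generated group of
subexponential growth.

1) {\rm (Chou \cite{Chou})} If $G$ is elementary amenable, then it is
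virtually nilpotent.

2) {\rm (Rosset \cite{Ros})} If $N$ is normal in $G$ and $G/N$ is
solvable, then $N$ is finitely generated.

3) {\rm (Morris \cite{Mor}, for all amenable groups)} If $G$ is left
orderable, then it is locally indicable.}
\medskip

We now derive Theorems 2.1 and 2.3 from Theorem 2.2 and the two
propositions. Similar reductions were used in work on the Gap
Conjecture by Grigorchuk \cite{Gri} and by Bartholdi, Tointon, and
Yadin \cite{BTY}.

\medskip
{\it Proof of Theorem 2.3.} By Theorem 2.2, there is a subgroup $K$ of
finite index in $G$ for which $r=b_1(K)$ is maximal. The first Betti
number does not decrease on passing to a subgroup of finite index, so
we may take $K$ normal. Let $N$ be the preimage in $K$ of the torsion
subgroup of $K/[K,K]$. Then $N$ is normal in $G$ and $K/N\cong \mathbb
Z^r$. By Proposition 3.1 and Rosset's theorem applied to $K$, the
group $N$ is finitely generated.

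Suppose that a subgroup of finite index $i$ in $N$ maps onto $\mathbb
Z$. Let $M$ be the intersection of the finitely many subgroups of
index $i$ in $N$. Then $M$ is normal in $G$, has finite index in $N$,
and satisfies $b_1(M)>0$. The group $G/[M,M]$ is elementary amenable,
and hence virtually abelian by Proposition 3.2. Its rank is
$r+b_1(M)$. Thus some subgroup of finite index in $G$ maps onto
$\mathbb Z^{r+1}$, contrary to the choice of $r$. $\square$

\medskip
{\it Proof of Theorem 2.1.} The group $G$ is locally indicable by
Proposition 3.1 and Morris's theorem. The subgroup $N$ of Theorem 2.3
is finitely generated and does not map onto $\mathbb Z$. Therefore
$N=1$. $\square$
\medskip

It remains to prove Propositions 3.1 and 3.2, which is done in Section
5, and Theorem 2.2, which is done in Section 6. The idea for the latter
is as follows. A virtually abelian quotient of rank $r$ gives a norm
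on $\mathbb R^r$, the stable norm of its word metric. The two
inequalities of Section 4 show that this norm has cotype $2$ and type
$2$, with constants depending only on $D$. It is therefore nearly
Euclidean. On the other hand, its unit ball lies in the convex hull of
$|S|$ orbits of a finite linear group. A random walk estimate bounds
the radii of these orbits. By a theorem of Green, such a convex hull is
thin in some direction when $r$ is large.


\section{Two inequalities for random paths.}

In Sections 4--6 we fix a group $G=\langle S\rangle$ and a map $f$
satisfying (\ref{emb}). Each quotient $Q$ of $G$ carries the word
metric defined by the image of $S$. Random elements of groups are
assumed to take finitely many values.

The first lemma is a form of the Markov convexity inequality of Lee,
Naor, and Peres \cite{LNP}. Mendel and Naor \cite{MN} showed that this
inequality passes to quotients. We give the proof in the form needed
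here.

\medskip
{\bf Lemma 4.1.} {\it Let $x=(x_0,\ldots ,x_n)$ be a random sequence
in a quotient $Q$ of $G$, with $x_0=1$. Let $\mathcal P$ be a set of
pairs $(t,k)$ of non--negative integers with $t+2^k\le n$. Suppose that
for each $(t,k)\in \mathcal P$ we are given a random sequence
$x^{t,k}$ which has the same law as $x$ and coincides with $x$ up to
time $t$. Then}
$$
\sum_{(t,k)\in \mathcal P}4^{-k}\,\mathbb E\,
d\big( x_{t+2^k},x^{t,k}_{t+2^k}\big)^2\le
16D^2\sum_{t=1}^n\mathbb E\, d(x_{t-1},x_t)^2 .
$$

{\it Proof.} For each $q\in Q$ choose a preimage $\hat q\in G$ of the
same length. Put $q_t=x_{t-1}^{-1}x_t$ and $u_t=f(\hat q_1\cdots \hat
q_t)$. Set $u_t=u_0$ for $t<0$ and $u_t=u_n$ for $t>n$. Define
$$
E_k=4^{-k}\sum_{t\in \mathbb Z}\|u_{t+2^k}-u_t\|^2,\qquad
\Delta_{t,k}=u_{t+2^k}-2u_t+u_{t-2^k}.
$$
The parallelogram identity gives
$4^{-k}\sum_t\|\Delta_{t,k}\|^2=4(E_k-E_{k+1})$. Hence
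\begin{equation}
\sum_{k\ge 0}\sum_{t\in \mathbb Z}4^{-k}\|\Delta_{t,k}\|^2\le 4E_0\le
4\sum_{t=1}^nd(x_{t-1},x_t)^2. \label{tel}
\end{equation}
Fix $(t,k)\in \mathcal P$, and construct $u'$ and $\Delta'$ from
$x^{t,k}$ in the same way. The sequences $u$ and $u'$ have the same law
and coincide up to time $t$. Thus
$u_{t+2^k}-u'_{t+2^k}=\Delta_{t,k}-\Delta'_{t,k}$. Since the map $G\to
Q$ does not increase distances, (\ref{emb}) yields
$$
\mathbb E\, d\big( x_{t+2^k},x^{t,k}_{t+2^k}\big)^2\le
D^2\,\mathbb E\|\Delta_{t,k}-\Delta'_{t,k}\|^2\le
4D^2\,\mathbb E\|\Delta_{t,k}\|^2 .
$$
The lemma now follows from (\ref{tel}). $\square$
\medskip

We will use one particular family of paths twice. Let $m\ge 1$ and
$n=2^{m+3}$. For $1\le j\le m$, a {\it $j$--block} is a set of the form
$\{a2^j+1,\ldots ,(a+1)2^j\}\subseteq \{1,\ldots ,n\}$. Assign
independent uniform signs to all these blocks. Let $\varepsilon_j(i)$
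be the sign of the $j$--block containing $i$, and put
$\varepsilon(i)=(\varepsilon_1(i),\ldots ,\varepsilon_m(i))$. A map
$F\colon \{\pm1\}^m\to Q$ defines the random path
$$
x_t=F(\varepsilon(1))F(\varepsilon(2))\cdots F(\varepsilon(t)).
$$
For $0\le t\le n/2$, let $I(t,j)$ be the first $j$--block all of whose
elements exceed $t$. Then
\begin{equation}
I(t,j)\subseteq \{t+1,\ldots ,t+2^{j+1}\}. \label{block}
\end{equation}
Let $x'$ be the path obtained by reversing the sign of this block. We
call the element
$$
w(t,j)=x_T^{-1}x'_T,\qquad T=t+2^{j+2},
$$
the {\it discrepancy} at $(t,j)$.

\medskip
{\bf Lemma 4.2.} {\it Let $\delta_1,\ldots ,\delta_m\ge 0$. Suppose
that $|w(t,j)|\ge 2^j\delta_j$ for all $t$, $j$ and all choices of
signs. Then
$$
\sum_{j=1}^m\delta_j^2\le 512\,D^2\,\mathbb E|F(\varepsilon)|^2,
$$
where $\varepsilon$ is uniform in $\{\pm1\}^m$.}
\medskip

{\it Proof.} Reversing the sign of $I(t,j)$ changes neither the law of
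the path nor its values up to time $t$. Apply Lemma 4.1 to the pairs
$(t,j+2)$. Its left side is at least $\frac n2\cdot \frac1{16}\sum_j
\delta_j^2$, and its right side is $16D^2n\,\mathbb
E|F(\varepsilon)|^2$. $\square$
\medskip

The second inequality is the known bound for the speed of random walks
which comes from Ball's notion of Markov type \cite{Ball}; see
\cite{ANP}, \cite{NP}.

\medskip
{\bf Lemma 4.3.} {\it Suppose that $G$ is amenable. Let $X_n$ be the
random walk on $G$, started at $1$, whose steps have a symmetric
finitely supported law. Then}
$$
\mathbb E|X_n|^2\le D^2n\,\mathbb E|X_1|^2 .
$$

{\it Proof.} Let $\psi(g)$ be the value of a right invariant mean on
the bounded function $h\mapsto \|f(hg)-f(h)\|^2$. Then $\psi$ is
conditionally negative definite and $D^{-2}|g|^2\le \psi(g)\le |g|^2$.
By Schoenberg's theorem, for each $\tau>0$ we can write
$e^{-\tau\psi(g)}=\langle \pi(g)\xi,\xi\rangle$, where $\pi$ is a
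unitary representation and $\xi$ is a unit vector. The operator
$P=\mathbb E\,\pi(X_1)$ is a self--adjoint contraction, so $1-P^n\le
n(1-P)$. Therefore
$$
\mathbb E\big( 1-e^{-\tau\psi(X_n)}\big) \le
n\,\mathbb E\big( 1-e^{-\tau\psi(X_1)}\big) .
$$
Dividing by $\tau$ and letting $\tau\to 0$, we obtain $\mathbb
E\,\psi(X_n)\le n\,\mathbb E\,\psi(X_1)$. $\square$


\section{Growth and nilpotent quotients.}

{\it Proof of Proposition 3.1.} Suppose that $G$ has exponential
growth, and let $\Sigma_n$ be the sphere of radius $n$. The sequence
$|\Sigma_n|$ is submultiplicative, so there is $h>0$ such that
$|\Sigma_n|\ge e^{hn}$ for all $n$.

Order the set $S$, and choose $x_n$ uniformly in $\Sigma_n$. Let $x_t$
be the element represented by the first $t$ letters of the
lexicographically least geodesic word for $x_n$. This prefix is the
least geodesic word for $x_t$. Thus $x_t$ determines $x_0,\ldots
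,x_{t-1}$. The Shannon entropies $H_t=H(x_t)$ consequently satisfy
$$
H_0=0,\qquad H_n\ge hn,\qquad 0\le H_{t+1}-H_t\le \log |S|.
$$
For $l\le hn/(4\log |S|)$ it follows that
\begin{equation}
\sum_{t=0}^{n-l}(H_{t+l}-H_t)\ge l\,(hn-2l\log |S|)\ge \frac{hln}2 .
\label{ent}
\end{equation}

Fix $t$. Let $x'$ be a copy of $x$ which coincides with $x$ up to time
$t$ and is conditionally independent of $x$ given $x_t$. Put
$g_{t,l}=(x'_{t+l})^{-1}x_{t+l}$. Then
$$
H_{t+l}-H_t=H(x_{t+l}\mid x_t)=H(x_{t+l}\mid x')\le H(g_{t,l}).
$$
Since $\sum_{g\in G}(2|S|)^{-|g|}\le 2$, Gibbs' inequality gives
$$
H(g_{t,l})\le \log 2+\log (2|S|)\,\mathbb E|g_{t,l}|.
$$
If also $l\ge 4/h$, then (\ref{ent}) implies $\sum_t\mathbb
E|g_{t,l}|\ge cln$, where $c=h/(4\log (2|S|))$. By the Cauchy--Schwarz
inequality,
$$
l^{-2}\sum_{t=0}^{n-l}\mathbb E|g_{t,l}|^2\ge c^2n .
$$
Lemma 4.1 now shows that there are at most $16D^2/c^2$ integer powers
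$l=2^k$, $k\ge 0$, between $4/h$ and $hn/(4\log |S|)$. This is false
for large $n$. $\square$
\medskip

The obstruction in the next proof is the failure of Markov
$2$--convexity in the Heisenberg group, which is due to Li \cite{Li}.
Lemma 4.2 gives a short direct argument.

\medskip
{\it Proof of Proposition 3.2.} By Proposition 3.1 and Chou's theorem,
every elementary amenable quotient of $G$ is virtually nilpotent.
Suppose that one of them is not virtually abelian. Then a subgroup of
finite index in $G$ maps onto a non--abelian torsion--free nilpotent
group. Factoring out the isolator of the third term of the lower
central series, we obtain a torsion--free nilpotent quotient $Q$ of
class exactly $2$. As embeddability passes to subgroups of finite
index, we may assume that $Q$ is a quotient of $G$ itself.

Choose non--commuting elements $p,q\in Q$ and write $qp=pqz$. The
element $z$ is central and has infinite order. The image of $q$ in
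$Q/[Q,Q]$ has infinite order as well, so $|q^uz^v|\ge c_1|u|$ for all
integers $u,v$. In a nilpotent group of class $2$, cyclic subgroups are
at most quadratically distorted, so $|z^v|\ge c_2\sqrt{|v|}$. These two
estimates and the triangle inequality give
\begin{equation}
|q^uz^v|\ge c_3\sqrt{|v|}. \label{dist}
\end{equation}
Here the positive constants $c_i$ are independent of $u$ and $v$.

Let $m=a^2$, where $a$ is a positive integer, and set
$$
F(\varepsilon)=p^aq^{\varepsilon_1+\cdots +\varepsilon_m}.
$$
Then $\mathbb E|F(\varepsilon)|^2\le 2a^2(|p|^2+|q|^2)$. Writing
$\sigma(i)=\sum_j\varepsilon_j(i)$ and collecting the powers of $p$ on
the left, we find
$$
x_T=p^{aT}\,q^{\sum_{i\le T}\sigma(i)}\,
z^{a\sum_{i\le T}(T-i)\sigma(i)} .
$$
Hence the discrepancy $w(t,j)$ has the form $q^uz^v$, where by
(\ref{block})
$$
|v|=2a\sum_{i\in I(t,j)}(t+2^{j+2}-i)\ge 4^{j+1}a .
$$
By (\ref{dist}), Lemma 4.2 applies with $\delta_j=2c_3\sqrt a$. It
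gives
$$
4c_3^2a^3\le 1024\,D^2a^2(|p|^2+|q|^2),
$$
which is false for large $a$. $\square$


\section{Estimating Betti numbers from above}

Let $Q$ be a quotient of $G$ with a normal subgroup $\Lambda\cong
\mathbb Z^r$ of finite index, where $r\ge 2$. We write $\Lambda$
additively and put $V=\Lambda\otimes \mathbb R$. Conjugation defines a
representation $\rho\colon Q\to GL(V)$ with finite image $\Phi$.

For $v\in \Lambda$, set
$$
\|v\|_{st}=\lim_{k\to \infty}\frac{|kv|}k ,
$$
where word length is measured in $Q$. The limit exists by
subadditivity, and $\|v\|_{st}\le |v|$. Since $\Lambda$ is undistorted
in $Q$, this function extends to a norm on $V$, the {\it stable norm}.
It is invariant under $\Phi$.

\medskip
{\bf Lemma 6.1.} {\it For all $v_1,\ldots ,v_m\in V$ and independent
uniform signs $\varepsilon_j$, one has}
$$
\frac1{128D^2}\sum_{j=1}^m\|v_j\|_{st}^2\le
\mathbb E\Big\| \sum_{j=1}^m\varepsilon_jv_j\Big\|_{st}^2\le
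\frac{\pi D^2}2\sum_{j=1}^m\|v_j\|_{st}^2 .
$$

{\it Proof.} By homogeneity and continuity, we may assume that all
$v_j$ lie in $\Lambda$. Let $k$ be a positive integer.

For the first inequality, take $F(\varepsilon)=k\sum_j\varepsilon_jv_j$.
The discrepancy at $(t,j)$ is $\pm 2^{j+1}kv_j$. Thus Lemma 4.2 applies
with $\delta_j=2k\|v_j\|_{st}$. Dividing its conclusion by $k^2$ and
letting $k\to \infty$, we obtain the required bound.

For the second inequality, choose a preimage $g_j\in G$ of $kv_j$ with
$|g_j|=|kv_j|$. Consider the random walk on $G$ whose step is
$g_j^{\pm1}$, with the index and the sign chosen uniformly. Its image
in $Q$ is $kY_n$, where $Y_n$ is the random walk on $\Lambda$ with
steps $\pm v_j$. The group $G$ is amenable by Proposition 3.1, so Lemma
4.3 gives
$$
k^2\,\mathbb E\|Y_n\|_{st}^2\le \frac{D^2n}m\sum_j|kv_j|^2 .
$$
Letting $k\to \infty$, we get
$$
\mathbb E\big\| \sqrt{m/n}\;Y_n\big\|_{st}^2\le
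D^2\sum_j\|v_j\|_{st}^2 .
$$
As $n\to \infty$, the vector $\sqrt{m/n}\;Y_n$ converges in law to
$\sum_j\gamma_jv_j$, where the $\gamma_j$ are independent standard
Gaussian variables. By Fatou's lemma, the same bound holds for
$\mathbb E\|\sum_j\gamma_jv_j\|_{st}^2$. Finally, write
$\gamma_j=\varepsilon_j|\gamma_j|$. Averaging over the $|\gamma_j|$ and
using Jensen's inequality, we have
$$
\frac2\pi\,\mathbb E\Big\| \sum_j\varepsilon_jv_j\Big\|_{st}^2\le
\mathbb E\Big\| \sum_j\gamma_jv_j\Big\|_{st}^2 .
$$
This completes the proof. $\square$
\medskip

We need two published results. The second one is the form in which
Green proves his theorem on the width of finite transitive sets. It
depends on the classification of finite simple groups.

\medskip
{\bf Theorem 6.1.} (Kwapie\'n \cite{Kw}; see also \cite{Pis}.) {\it Let
$(V,\|\cdot \|)$ be a finite dimensional normed space. Suppose that
$$
A^{-2}\sum_j\|v_j\|^2\le \mathbb E\Big\| \sum_j\varepsilon_jv_j\Big\|^2
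\le B^2\sum_j\|v_j\|^2
$$
for all finite families of vectors. Then $V$ has a Euclidean norm
$\|\cdot \|_2$ with $\|v\|_2\le \|v\|\le AB\|v\|_2$ for all $v$.}
\medskip

{\bf Theorem 6.2.} (Green \cite{Gre}.) {\it There is an absolute
constant $C_0$ with the following property. For every finite group
$\Phi\le U(r)$, $r\ge 2$, there is a probability measure $\nu$ on the
unit sphere of $\mathbb C^r$ such that
$$
\int \max_{\varphi\in \Phi}|\langle \varphi v,w\rangle|^2\,d\nu(w)\le
\frac{C_0\|v\|_2^2}{\log r}
$$
for all $v\in \mathbb C^r$.}
\medskip

By Lemma 6.1 and Theorem 6.1, there is a Euclidean norm on $V$ such
that
\begin{equation}
\|v\|_2\le \|v\|_{st}\le 15D^2\|v\|_2 . \label{euc}
\end{equation}
Averaging $\|\cdot \|_2^2$ over $\Phi$ preserves (\ref{euc}). We may
therefore assume that $\Phi$ acts by orthogonal transformations.

The generators of $Q$ need not belong to $\Lambda$, and the index of
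$\Lambda$ may be arbitrarily large. The next lemma assigns to the
generators translation vectors whose lengths are bounded independently
of this index. We use the same letter for an element of $G$ and its
image in $Q$.

\medskip
{\bf Lemma 6.2.} {\it There is a map $\theta\colon Q\to V$ such that
$\theta(v)=v$ for $v\in \Lambda$,
\begin{equation}
\theta(qq')=\theta(q)+\rho(q)\theta(q') \label{coc}
\end{equation}
for all $q,q'\in Q$, and}
\begin{equation}
\sum_{s\in S}\|\theta(s)\|_2^2\le D^2|S| . \label{en}
\end{equation}

{\it Proof.} Fix a transversal $R$ of $\Lambda$ in $Q$. For $q\in Q$
and $y\in R$, write $qy=\lambda(q,y)y'$ with $\lambda(q,y)\in \Lambda$
and $y'\in R$. The map
$$
\theta_0(q)=\frac1{|R|}\sum_{y\in R}\lambda(q,y)
$$
satisfies (\ref{coc}) and is the identity on $\Lambda$. The same is
true of
$$
\theta(q)=\theta_0(q)+\rho(q)\xi-\xi
$$
for any $\xi\in V$. Choose $\xi$ so as to minimize the left side of
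(\ref{en}). Then $\sum_s\langle \theta(s),\rho(s)\eta-\eta\rangle=0$
for every $\eta\in V$. Since $\rho(s)^{-1}\theta(s)=-\theta(s^{-1})$
and $S$ is symmetric, this means that
$$
\sum_{s\in S}\theta(s)=0 .
$$

Let $X_n$ be the random walk with steps uniform in $S$. By (\ref{coc})
and the last equality, $\theta(X_n)$ is a martingale. As $\rho$ is
orthogonal,
\begin{equation}
\mathbb E\|\theta(X_n)\|_2^2=\frac n{|S|}\sum_{s\in S}\|\theta(s)\|_2^2 .
\label{mart}
\end{equation}
On the other hand, if $q=vy$ with $v\in \Lambda$ and $y\in R$, then
$\theta(q)=v+\theta(y)$ and $\|v\|_2\le \|v\|_{st}\le |q|+|y|$. Hence
$\|\theta(q)\|_2\le |q|+L$ for a constant $L$ independent of $q$. By
Lemma 4.3, the left side of (\ref{mart}) is at most $(D\sqrt n+L)^2$.
Dividing by $n$ and letting $n\to \infty$, we obtain (\ref{en}).
$\square$

\medskip
{\it Proof of Theorem 2.2.} Replacing $K$ by its normal core, we may
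assume that $K$ is normal. We may also assume that $r=b_1(K)\ge 2$. Let
$N$ be the preimage in $K$ of the torsion subgroup of $K/[K,K]$. We
apply the preceding construction to $Q=G/N$ and $\Lambda=K/N$.

Regard $\Phi$ as a unitary group on $V\otimes \mathbb C$. Apply Theorem
6.2 to each vector $\theta(s)$ and sum over $s\in S$. In view of
(\ref{en}), there is a unit vector $w\in V\otimes \mathbb C$ for which
the number
$$
\alpha=\max_{s\in S,\;\varphi\in \Phi}
|\langle \varphi\,\theta(s),w\rangle|
$$
satisfies
\begin{equation}
\alpha^2\le \frac{C_0D^2|S|}{\log r}. \label{thin}
\end{equation}
By (\ref{coc}), each vector $\theta(q)$ is a sum of $|q|$ vectors of
the form $\varphi\,\theta(s)$. Thus $|\langle \theta(q),w\rangle|\le
\alpha|q|$. Taking $q=kv$ with $v\in \Lambda$, letting $k\to \infty$,
and using (\ref{euc}), we obtain
$$
|\langle v,w\rangle|\le \alpha\|v\|_{st}\le 15D^2\alpha\|v\|_2 .
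$$
By homogeneity and continuity, this holds for every $v\in V$. Applied
to the real and imaginary parts of $w$, it shows that each of them has
norm at most $15D^2\alpha$. Hence $1\le 450D^4\alpha^2$. Together with
(\ref{thin}), this gives
$$
\log r\le 450\,C_0D^6|S| ,
$$
as required. $\square$


\section{Applications}

{\it Proof of Corollary 2.1.} Let $G$ be a finitely generated
embeddable group in one of the three classes, and let $N$ be the
subgroup given by Theorem 2.3. A finitely generated finite--by--abelian
group is virtually abelian, so it is enough to show that $N$ is finite.

1) If $G$ is locally indicable, then $N=1$, because $N$ is finitely
generated and does not map onto $\mathbb Z$.

2) Homeomorphisms of the line extend to its one point compactification.
We may therefore assume that $G$ acts faithfully on the circle. Let
$N_1$ be the orientation preserving subgroup of $N$, which has index at
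most $2$. It is amenable by Proposition 3.1, so it preserves a
probability measure on the circle. In this situation the rotation
number is a homomorphism $N_1\to \mathbb R/\mathbb Z$, and its kernel
$N_2$ fixes the support of the measure pointwise (see \cite{Ghys}).

The image of this homomorphism is a finitely generated abelian group.
It is finite, since $N$ is not virtually indicable. Thus $N_2$ has
finite index in $N$. As $N_2$ fixes a point of the circle, it is left
orderable, and hence locally indicable by Morris's theorem. But $N_2$
is finitely generated and does not map onto $\mathbb Z$. Therefore
$N_2=1$.

3) Let $Q$ be a torsion--free elementary amenable quotient of $G$. By
Proposition 3.2, the image of $N$ in $Q$ is a finitely generated
virtually abelian group. It is not virtually indicable, so it is
finite, and hence trivial. By assumption, such quotients separate the
elements of $G$. Thus $N=1$. $\square$
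\medskip

Finally, Theorem 2.2 gives information about virtually abelian groups
themselves. The following bound is independent of the point group and
depends on the generating set only through its size.

\medskip
{\bf Corollary 7.1.} {\it There is an absolute constant $c>0$ such that
if $G=\langle S\rangle$ contains $\mathbb Z^r$, $r\ge 2$, as a subgroup
of finite index, then every embedding of $G$ into a Hilbert space has
distortion at least $c\,(\log r/|S|)^{1/6}$.}
\medskip

{\it Proof.} Apply Theorem 2.2 with $K=\mathbb Z^r$. $\square$


\begin{thebibliography}{99}

\bibitem{ANP} T. Austin, A. Naor, Y. Peres, {\it The wreath product of
$\mathbb Z$ with $\mathbb Z$ has Hilbert compression exponent $2/3$},
Proc. Amer. Math. Soc. {\bf 137} (2009).

\bibitem{Ball} K. Ball, {\it Markov chains, Riesz transforms and
Lipschitz maps}, Geom. Funct. Anal. {\bf 2} (1992).

\bibitem{BTY} L. Bartholdi, M. Tointon, A. Yadin, {\it A reduction of
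the (slightly weakened) gap conjecture}, arXiv:2612.27599.

\bibitem{BS} I. Benjamini, O. Schramm, {\it Every graph with a positive
Cheeger constant contains a tree with a positive Cheeger constant},
Geom. Funct. Anal. {\bf 7} (1997).

\bibitem{Bou} J. Bourgain, {\it The metrical interpretation of
superreflexivity in Banach spaces}, Israel J. Math. {\bf 56} (1986).

\bibitem{Chou} C. Chou, {\it Elementary amenable groups}, Illinois J.
Math. {\bf 24} (1980).

\bibitem{CT} Y. de Cornulier, R. Tessera, {\it Quasi-isometrically
embedded free sub-semigroups}, Geom. Topol. {\bf 12} (2008).

\bibitem{CTV} Y. de Cornulier, R. Tessera, A. Valette, {\it Isometric
group actions on Hilbert spaces: growth of cocycles}, Geom. Funct.
Anal. {\bf 17} (2007).

\bibitem{Ghys} \'E. Ghys, {\it Groups acting on the circle}, Enseign.
Math. {\bf 47} (2001).

\bibitem{Gre} B. Green, {\it On the width of transitive sets: bounds on
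matrix coefficients of finite groups}, Duke Math. J. {\bf 169} (2020).

\bibitem{Gri} R. Grigorchuk, {\it On the gap conjecture concerning
group growth}, Bull. Math. Sci. {\bf 4} (2014).

\bibitem{GM} R. Grigorchuk, A. Mach\`\i, {\it On a group of
intermediate growth that acts on a line by homeomorphisms}, Math. Notes
{\bf 53} (1993).

\bibitem{Kw} S. Kwapie\'n, {\it Isomorphic characterizations of inner
product spaces by orthogonal series with vector valued coefficients},
Studia Math. {\bf 44} (1972).

\bibitem{LNP} J. R. Lee, A. Naor, Y. Peres, {\it Trees and Markov
convexity}, Geom. Funct. Anal. {\bf 18} (2009).

\bibitem{Li} S. Li, {\it Markov convexity and nonembeddability of the
Heisenberg group}, Ann. Inst. Fourier {\bf 66} (2016).

\bibitem{MN} M. Mendel, A. Naor, {\it Markov convexity and local
rigidity of distorted metrics}, J. Eur. Math. Soc. {\bf 15} (2013).

\bibitem{Mor} D. W. Morris, {\it Amenable groups that act on the line},
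Algebr. Geom. Topol. {\bf 6} (2006).

\bibitem{NP} A. Naor, Y. Peres, {\it Embeddings of discrete groups and
the speed of random walks}, Int. Math. Res. Not. (2008).

\bibitem{Pau} S. D. Pauls, {\it The large scale geometry of nilpotent
Lie groups}, Comm. Anal. Geom. {\bf 9} (2001).

\bibitem{Pis} G. Pisier, {\it Factorization of linear operators and
geometry of Banach spaces}, CBMS Regional Conf. Ser. in Math. {\bf 60},
Amer. Math. Soc., 1986.

\bibitem{Ros} S. Rosset, {\it A property of groups of non-exponential
growth}, Proc. Amer. Math. Soc. {\bf 54} (1976).

\end{thebibliography}

\end{document}
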